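\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=red,urlcolor=red]{hyperref}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fc}{\mathfrak c}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
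\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The cycle classes of isogeny leaves]{The Cycle Classes of the Isogeny Leaves\\
of principally polarized abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the cycle class of every non-supersingular isogeny leaf in the
rational Chow ring of the compactified moduli space of principally polarized
abelian varieties over $\overline{\FF}_p$. It is a single Schubert class, read
off from the Newton polygon, times a product of factors $p^h-1$ over hook
lengths. The proof gives all Chern numbers of the Hodge bundle on the
irreducible components of the Siegel Rapoport--Zink spaces, for every dimension,
every prime and every Newton polygon. We give applications to the supersingular
locus and to isogenies with Jacobians.
\end{abstract}

\maketitle

\begin{section}{Introduction}
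An abelian variety in characteristic $p>0$ can move in a complete family without
leaving its isogeny class. The maximal irreducible families of this kind in the
moduli space $\A_g$ of principally polarized abelian varieties are the isogeny
leaves of Oort \cite{Oort-Fol}. They are the images of the irreducible
components of the reduced Rapoport--Zink spaces, and they sweep out each Newton
polygon stratum. In the supersingular stratum $S_g$ the leaves are the
irreducible components. In every other stratum they vary continuously.

The dimension of the leaves is known by work of Oort and Viehmann
\cite{Oort-Fol,Viehmann}, but very little is known about their intersection
theory. The Hodge bundle has degree $p-1$ on the lines of Moret-Bailly
\cite{MB}. Its Chern numbers on the components of $S_3$ were found by Ekedahl and
van der Geer, see \cite{vdG}. Van der Geer and Harashita \cite{vdG-H} studied the
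components of $S_4$ by means of an explicit model, and they left open the
determination of the degree of $S_g$ for larger $g$. For the non-supersingular
leaves of dimension greater than one we know of no formula in the literature.

In this paper we treat all Newton polygons at once. We view a symmetric Newton
polygon $\xi$ as a convex function on $[0,2g]$ with $\xi(0)=0$ and $\xi(2g)=g$,
and we attach to it the strict partition $\nu=\nu(\xi)$ with parts
$$
\nu_i=\#\{u\in\{1,\ldots,g\} : \xi(u)\geq i\}\, .
$$
The leaves have dimension $|\nu|=\sum_i\nu_i$. Let $\nu^{\vee}$ be the partition
whose parts form the complement of the parts of $\nu$ in $\{1,\ldots,g\}$. We put
$$
h_{\nu}(p)=\prod_i\prod_{j=1}^{\nu_i}(p^j-1)\;
\prod_{i<j}\frac{p^{\nu_i+\nu_j}-1}{p^{\nu_i-\nu_j}-1}\, ,
$$
where the indices run over the non-zero parts. This is the product of the
$p^h-1$ over the hook lengths $h$ of the shifted diagram of $\nu$. Finally,
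$Q_{\kappa}$ denotes the Schur $Q$-polynomial in the Chern classes $\lambda_i$ of
the Hodge bundle, and $v(g)$ is the degree of $\lambda_1\cdots\lambda_g$ on a
smooth toroidal compactification $\tilde{\A}_g$.

\begin{theorem}\label{ClassThm}
Let $p$ be any prime and let $I$ be an isogeny leaf in
$\A_g\otimes\overline{\FF}_p$ whose Newton polygon $\xi$ is not supersingular.
Then the cycle class of $I$ in the rational Chow ring of
$\tilde{\A}_g\otimes\overline{\FF}_p$ is tautological, and
$$
[I]=\frac{h_{\nu}(p)}{v(g)}\, Q_{\nu^{\vee}}\, ,\qquad \nu=\nu(\xi)\, .
$$
\end{theorem}

Note that the theorem concerns a single leaf and not an average. It rests on the
following local statement, which includes the supersingular case.

\begin{theorem}\label{NumberThm}
Let $\xi$ be any symmetric Newton polygon and let $I$ be an irreducible
component of the corresponding reduced Rapoport--Zink space. For every strict
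partition $\kappa$ of $\dim I$ we have
$$
\int_I Q_{\kappa}=\begin{cases} h_{\nu}(p) & \text{if $\kappa=\nu(\xi)$},\\
0 & \text{otherwise}.\end{cases}
$$
\end{theorem}

For example, for $g=5$ and slopes $2/5$ and $3/5$ the leaves are complete
fourfolds of simple abelian varieties, we have $\nu=(3,1)$, and $\lambda_1^4$ has
degree $8(p-1)^2(p^3-1)(p^4-1)$ on each of them.

The proof uses no explicit model of $I$. The vanishing in Theorem
\ref{NumberThm} is proved in characteristic zero, on the tube of $I$. There a
Schubert cycle splits into pieces indexed by $\ZZ$, and a connected family of
subbundles on the Fargues--Fontaine curve carries each piece to a piece with a
shifted index. The one remaining number comes from B\'ezout's theorem, because
the generators of the Dieudonn\'e modules of the points of $I$ fill out a weighted
complete intersection. To pass to the Chow ring we degenerate a leaf into the
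supersingular locus and take an average.

As a special case we obtain the cycle class of $S_g$ with its exact coefficient
(Corollary \ref{Sg}). For $g\leq 3$ this is the known formula. For $g=4$ and
$g=5$ it disagrees with the formulas stated in \cite{vdG-H}, see Remark
\ref{comparison}. We also deduce that in every characteristic all abelian
varieties of dimension $5$ or $6$ with $\xi(g)=(g-1)/2$ are isogenous to
Jacobians (Corollary \ref{Jac}). We do not determine the Chow classes of the
individual supersingular components.
\end{section}

\tableofcontents

\begin{section}{Schubert classes in the tautological ring}\label{taut}
Throughout we put $k=\overline{\FF}_p$ and $W=W(k)$, and $\A_g$ denotes the
moduli stack over $k$. Chow groups have rational coefficients. The total Chern
class $\lambda(z)=\sum\lambda_iz^i$ of the Hodge bundle $\EE$ satisfies
\begin{equation}\label{mumford}
\lambda(z)\lambda(-z)=1\, .
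\end{equation}
The $\lambda_i$ generate the tautological ring $R_g$ of $\tilde{\A}_g$, which is
isomorphic to the cohomology ring of the Lagrangian Grassmannian $LG$. It
contains the classes of the closed Ekedahl--Oort strata, see \cite{vdG,E-vdG}.

We put $Q_{(a,b)}=\lambda_a\lambda_b+2\sum_{i=1}^b(-1)^i\lambda_{a+i}\lambda_{b-i}$.
For a strict partition $\kappa$, padded by a zero to even length if necessary,
$Q_{\kappa}$ is the Pfaffian of the $Q_{(\kappa_i,\kappa_j)}$. It vanishes if
$\kappa_1>g$. For $\kappa_1\leq g$ it corresponds by \cite{Pragacz} to the class
of the Schubert variety
\begin{equation}\label{schubert}
\{L\in LG : \dim (L\cap U_{g+1-\kappa_i})\geq i \text{ for all parts $\kappa_i$}\}\, ,
\end{equation}
where $U_{\bullet}$ is an isotropic flag. These classes form a basis of $R_g$,
and for $|\kappa|=|\mu|$ we have
\begin{equation}\label{duality}
\deg Q_{\kappa}Q_{\mu^{\vee}}=\begin{cases} v(g) & \kappa=\mu,\\ 0 & \kappa\neq\mu.\end{cases}
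\end{equation}

We need two identities. The first is the Cauchy identity \cite[III.8]{Macdonald},
a formal consequence of (\ref{mumford}):
\begin{equation}\label{cauchy}
\prod_j\lambda(y_j)=\sum_{\kappa}P_{\kappa}(y_1,y_2,\ldots)\, Q_{\kappa}\, ,
\end{equation}
with $P_{\kappa}$ the Schur $P$-function. The second is Kawanaka's product
formula for the value of $P_{\kappa}$ at a geometric progression, see
\cite[Section 3]{Rosengren}. In our notation it reads
\begin{equation}\label{kawanaka}
P_{\kappa}(p^{-1},p^{-2},\ldots)=\frac{b_{\kappa}(p)}{h_{\kappa}(p)}\, ,\qquad
b_{\kappa}(p)=\prod_i p^{(i-1)\kappa_i}\prod_{c=1}^{\kappa_i-1}(1+p^c)\, .
\end{equation}
\end{section}

\begin{section}{Isogeny leaves}\label{leaves}
We use covariant Dieudonn\'e modules over the ring $A=W[F,V]$. Let $D$ be the
isocrystal, with its alternating form $\langle\, ,\, \rangle$, of a principally
polarized $p$-divisible group with Newton polygon $\xi$. The dual of a lattice
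$M\subset D$ is denoted by $M^t$. Let $\cM$ be the Rapoport--Zink space over $W$
of quasi-isogenies that preserve the polarization \cite{R-Z}. Its $k$-points are
the Dieudonn\'e lattices $M\subset D$ with $M=M^t$. The irreducible components of
$\cM_{\rm red}$ are projective varieties. They are permuted by the group $J$ of
similitudes of $(D,F)$ with multiplier in $\ZZ_p^{\times}$. We use the following
known facts.

\begin{enumerate}
\item[(R1)] Every irreducible component of $\cM_{\rm red}$ has dimension
$$
d=\sum_{u=1}^g\lfloor\xi(u)\rfloor=|\nu|\, ,
$$
and its general point has $a$-number at most $1$. See \cite{Viehmann} for odd
$p$, and \cite{Oort-NP,Oort-Fol,Zhu} for all $p$.
\item[(R2)] The group $J$ acts transitively on the irreducible components, and
the stabilizer of a component is a maximal compact subgroup of $J$.
\end{enumerate}
Fact (R2) is a case of \cite[Theorem A]{HZZ}. That theorem indexes the orbits by
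a basis of a weight space of the spin representation, which has dimension one,
and it says that the stabilizers are parahoric subgroups of maximal volume. Every
compact subgroup of $J$ lies in a parahoric subgroup, because the fundamental
groups of the Levi subgroups of ${\rm GSp}_{2g}$ are torsion free.

Let $X$ be a principally polarized abelian variety over $k$ whose polarized
isocrystal is identified with $D$. It defines a uniformization morphism
$\Theta:\cM_{\rm red}\to\A_g$. An {\sl isogeny leaf} is the image of an
irreducible component $I$ under such a morphism. By its cycle class $[I]$ we mean
$\Theta_*[I]$.

If $\xi$ has slopes $0$ and $1$, then the $p$-divisible group over $I$ is the
product of a constant ordinary group and a local-local group. Indeed, the
projectors of $D$ onto these parts preserve every Dieudonn\'e lattice and $I$ is
reduced. Omitting the ordinary factor changes neither $I$, nor $\nu$, nor the
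classes $\lambda_i$ on $I$. In Sections \ref{lattices}, \ref{pairings}, \ref{ci}
and \ref{numbers} we may therefore assume that $\xi$ has no slopes $0$ and $1$.
\end{section}

\begin{section}{Dieudonn\'e modules of $a$-number one}\label{lattices}
In this section we place all the lattices of a component between two fixed
lattices. The method goes back to de Jong and Oort \cite{dJ-O} and to Viehmann
\cite{Viehmann}. Lemma \ref{conductor} is a form of the computation of minimal
submodules by Lau, Nicole and Vasiu \cite{LNV}. We give a proof of the statement
that we need.

Put $f_c=\lfloor\xi(g-c)\rfloor$ for $0\leq c\leq g$ and $f_c=0$ for $c>g$. The set
$$
\Gamma=\{(a,b)\in\ZZ_{\geq 0}^2 : \min(a,b)<f_{|a-b|}\}
$$
is a symmetric Young diagram. Its boxes with $a\geq b$ are the $(i-1+c,\,i-1)$
with $0\leq c<\nu_i$. So there are $d$ of these, and $\Gamma$ has $\delta=2d-f_0$
boxes in all. Let $\fc\subset A$ be the two-sided ideal spanned by the monomials
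$F^aV^b$ with $(a,b)\notin\Gamma$. Then $A/\fc$ has length $\delta$.

Write $D=\oplus_sD_s$, where $F$ has slope $s$ on $D_s$. A monomial $F^aV^b$ with
$a,b\in\ZZ$ has {\sl weight} $as+b(1-s)$ on $D_s$. We call a lattice {\sl minimal}
if it is a direct sum of lattices in the $D_s$ that are stable under all
monomials of non-negative weight. The dual of a minimal lattice is minimal. The
{\sl hull} of a lattice is the smallest minimal lattice that contains it.

\begin{lemma}\label{conductor}
Let $M=M^t$ be a Dieudonn\'e lattice with $a$-number $1$ and hull $\Lambda$. Then
$\fc\Lambda\subset\Lambda^t$ and $M/\Lambda^t\cong A/\fc$. In particular
$\Lambda/M$ has length $\delta$.
\end{lemma}
\begin{proof}
Write $M=Ax$ and $x=\sum x_s$. Then $\Lambda=\oplus\Lambda_s$, where $\Lambda_s$
is spanned by the images of $x_s$ under the monomials of non-negative weight. We
say that $y\in D_s$ has weight $w(y)\geq j$ if it lies in the image of
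$\Lambda_s$ under a monomial of weight $j$. Write $s=m/(m+n)$ in lowest terms and
$\dim D_s=r(m+n)$. The graded pieces of the weight filtration have dimension $r$,
and $\tau=F^nV^{-m}$ acts bijectively on them. Call $y$ {\sl generic} if the
$\tau^iy$ span the graded piece of weight $w(y)$. Then any $r$ consecutive ones
span it. The vector $x_s$ is generic of weight $0$.

An integer $j>rmn-m-n$ can be written as $am+bn$ with $a,b\geq 0$ in at least $r$
ways, and the corresponding monomials differ by consecutive powers of $\tau$.
Hence for generic $y$ we have
\begin{equation}\label{semigroup}
Ay\supset\{z\in D_s : w(z)>w(y)+s(1-s)\dim D_s-1\}\, .
\end{equation}

In particular a generic $y\in D_t$ generates the isocrystal $D_t$. Put
$N=\dim D_t$. The monic relation between $y,Fy,\ldots,F^Ny$ has a Newton polygon
with the single slope $t$. So $y$ is killed by an element
$$
\Psi=\sum_{i=0}^N a_iF^{(1-t)N-i}\in A\, ,\qquad a_0=1,\quad {\rm ord}_p\,a_i\geq it,\quad
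{\rm ord}_p\,a_N=Nt\, .
$$
On $D_s$ with $s\neq t$ this element has a unique term of lowest weight, namely
the first if $s<t$ and the last if $s>t$. So $\Psi$ preserves generic vectors of
$D_s$ and raises their weight by $N\min(s(1-t),t(1-s))$. We apply such elements
to $x$ in succession to kill all components but the one in $D_s$, and then we use
(\ref{semigroup}). This shows that $M$ contains the minimal lattice
$$
\Lambda^-=\bigoplus_s\{z\in D_s : w(z)>\beta_s-1\}\, ,\qquad
\beta_s=\sum_t\min(s(1-t),t(1-s))\dim D_t\, .
$$
Since $M=M^t$, the lattice $\Lambda^t$ is the largest minimal lattice in $M$.
Hence $\Lambda^-\subset\Lambda^t$.

Let $\ell_s$ be the affine function that extends the side of $\xi$ of slope $s$.
With $u=\sum_{t\leq s}\dim D_t$ we find $\beta_s=\xi(u)+s(g-u)=\ell_s(g)$. If
$(b+c,b)\notin\Gamma$ and $c\geq 0$, then $b+1>\ell_s(g-c)=\beta_s-cs$ for all
$s$. This says that $F^{b+c}V^b$ has weight greater than $\beta_s-1$ on $D_s$.
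The same holds for $F^bV^{b+c}$, because $\beta_s=\beta_{1-s}$. Thus
$\fc\Lambda\subset\Lambda^-$, and $M/\Lambda^-$ is a quotient of $A/\fc$.

If $D$ has $\rho$ simple summands, then $\Lambda/\Lambda^-$ has length
$\sum_s\beta_s\dim D_s-2g+\rho$. The sum $\sum_s\beta_s\dim D_s$ is twice the area
between $\xi$ and the polygon with vertices $(0,0)$, $(g,0)$, $(2g,g)$. This
region has $2g+\rho$ lattice points on its boundary and $\delta-\rho+1$ in its
interior. By Pick's formula $\Lambda/\Lambda^-$ has length $2\delta$. On the other
hand
$$
{\rm length}\,\Lambda/M={\rm length}\,M/\Lambda^t\leq{\rm length}\,M/\Lambda^-\leq\delta\, .
$$
The first and third terms add up to $2\delta$, so equality holds throughout.
\end{proof}

\begin{corollary}\label{hull}
For each irreducible component $I$ there is a minimal lattice $\Lambda$ that
contains every $M\in I(k)$ with colength $\delta$. It is the hull of every
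$M\in I(k)$ of $a$-number $1$. No other component has all its lattices inside
$\Lambda$.
\end{corollary}
\begin{proof}
The lattices of $I$ are bounded. Between two given lattices there are only
finitely many minimal ones, since these are spanned by $\tau$-invariant vectors.
The condition $M\subset\Lambda$ is closed and $I$ is irreducible, so the first
two assertions follow from (R1) and Lemma \ref{conductor}. The stabilizer of
$\Lambda$ in $J$ is compact and contains the stabilizer of $I$, so the two
coincide by (R2). A second component inside $\Lambda$ has the same hull. It is of
the form $jI$ with $j\Lambda=\Lambda$, and therefore equals $I$.
\end{proof}

In particular a point of $a$-number at most $1$ lies on only one component.
\end{section}

\begin{section}{The vanishing of Schubert classes on a leaf}\label{vanishing}
In this section $\xi$ is arbitrary and $\ell\neq p$ is a prime.

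\begin{theorem}\label{VanThm}
Let $I$ be an irreducible component of $\cM_{\rm red}$ and let $\kappa$ be a
strict partition with $\kappa_i>\nu_i$ for some $i$. Then $Q_{\kappa}$ vanishes in
$H^*(I,\ZZ_{\ell})$.
\end{theorem}

We first describe the set-up. Let $C$ be a complete algebraically closed
extension of $W[1/p]$ and let $\cM_C$ be the generic fibre of $\cM$ over $C$. The
Hodge filtration $\Fil\subset D\otimes\cO$ defines the period morphism from
$\cM_C$ to the Lagrangian Grassmannian $LG$ of $D\otimes C$, and $\Fil\cong\EE$.

The isocrystal defines a vector bundle $\cE$ on the Fargues--Fontaine curve
\cite{F-F}. It has an alternating form with values in $\cO(1)$, its
Harder--Narasimhan slopes are the slopes of $\xi$, and its fibre at the point
$\infty$ is $D\otimes C$. A subsheaf of $\cE$ of rank $u$ has degree at most the
sum of the $u$ largest slopes, which is $u-\xi(u)$. We use the following three
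results.

\begin{enumerate}
\item[(F1)] Over a perfectoid space mapping to $\cM_C$ there is an exact sequence
on the relative curve
$$
0\to V_pG\otimes\cO\to\cE\to i_{\infty *}(D\otimes\cO/\Fil)\to 0\, ,
$$
where $V_pG=T_pG[1/p]$ is the rational Tate module of the universal group
\cite[Sections 5.1 and 6.3]{S-W}.
\item[(F2)] Let $\mathcal F_1$ and $\mathcal F_2$ be semistable, with the slope
of $\mathcal F_1$ less than that of $\mathcal F_2$. Then the semistable bundle
with the rank and degree of $\mathcal F_1\oplus\mathcal F_2$ is an extension of
$\mathcal F_2$ by $\mathcal F_1$ \cite[Theorem 1.1.2]{BFH}.
\item[(F3)] The functor of global sections of a semistable bundle with slope in
$(0,1]$ is represented by a perfectoid open ball over the tilt $C^{\flat}$
\cite[Proposition II.2.5]{F-S}.
\end{enumerate}

It is a familiar point in the theory of period domains that a subbundle of $\cE$
of large degree forbids a Schubert condition, see for example \cite{CFS}. By
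itself this proves Theorem \ref{VanThm} only with $\lceil\xi\rceil$ in place of
$\xi$ in the definition of $\nu$. The following family takes care of the
remaining cases.

\begin{lemma}\label{family}
Let $1\leq u\leq g$. Then $\cE$ has an isotropic subbundle $\cU$ of rank $u$ and
degree $u-\lceil\xi(u)\rceil$. If $\xi(u)\notin\ZZ$, then $\cU$ can be chosen
together with an affinoid perfectoid space $S$ over $C$ and a homomorphism
$\iota:\cU\to\cE$ over $S$ such that
\begin{enumerate}
\item at every geometric point of $S$ the map $\iota$ embeds $\cU$ as an isotropic
subbundle;
\item there are $s_0,s_1\in S(C)$ in the same connected component of $S$ such that
$\iota_{s_0}$ and $\iota_{s_1}$ have the same image and
$\wedge^u\iota_{s_1}=p^r\wedge^u\iota_{s_0}$ with $r>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The part of $\cE$ with slopes greater than $1/2$ is isotropic and orthogonal to
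the part of slope $1/2$. The latter is an orthogonal sum of hyperbolic planes
$\cO(1/2)^2$ and at most one $\cO(1/2)$. We take stable summands in order of
decreasing slope. This gives an isotropic summand $\cE'$ of rank $u-r$ and a
further stable summand $\cE''$, orthogonal to $\cE'$, with
$0\leq r<{\rm rank}\,\cE''$. Either $\cE''$ is isotropic or $r\leq 1$. If $\cE''$
has slope $\mu$, then $u-\xi(u)=\deg\cE'+r\mu$. This is an integer only for $r=0$,
and in that case we take $\cU=\cE'$.

Let $r>0$, and let $\mathcal F$ be semistable of rank $r$ and degree
$\lfloor r\mu\rfloor$. We put $\cU=\cE'\oplus\mathcal F$ and
$\iota={\rm id}\oplus\psi$ with $\psi:\mathcal F\to\cE''$. If $\psi$ is injective,
then the image of $\iota$ is isotropic, and it is saturated because its degree is
the largest possible. By (F2) there is an injective $\psi_0$.

By (F3) the maps $\psi$ form a perfectoid open ball. The map $\wedge^r\psi$ is a
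section of a semistable bundle of slope $r\mu-\lfloor r\mu\rfloor$, so it takes
values in another such ball. Hence there is an analytic function $\Delta$ on the
first ball that vanishes at all non-injective $\psi$, but vanishes neither at
$\psi_0$ nor at $p\psi_0$. Map the perfectoid closed unit disc linearly to the
ball, sending $0$ to $\psi_0$ and $1$ to $p\psi_0$. Let $S$ be the untilt of the
rational subset of the disc on which
$|\Delta|\geq\min(|\Delta(\psi_0)|,|\Delta(p\psi_0)|)$. It contains the supremum
norms of all discs with centre $0$ or $1$, and these form a path from $s_0=0$ to
$s_1=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{VanThm}]
For a sufficiently divisible level prime to $p$ the uniformization embeds $I$ in
the Siegel moduli scheme over $W$. By the Serre--Tate theorem the completions of
$\cM$ and of this smooth scheme along $I$ agree. By Berkovich's theorem on
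vanishing cycles \cite[Theorem 3.1]{Berkovich} the cohomology of $I$ with
coefficients $\ZZ/\ell^m$ equals that of the tube of $I$ in $\cM_C$, compatibly
with Chern classes. The cohomology of the tube is the inverse limit of the finite
cohomology groups of its quasi-compact open subsets. It is therefore enough to
show that $Q_{\kappa}=0$ in $H^*(Y,\ZZ/\ell^m)$ for every quasi-compact open
$Y\subset\cM_C$.

We may assume $\kappa_1\leq g$. Put $u=g+1-\kappa_i$. The hypothesis
$\kappa_i>\nu_i$ means that $\xi(u)<i$. Consider a geometric point of $Y$ and an
embedding $\iota$ of $\cU$ as in Lemma \ref{family}. Let $U$ be the fibre of its
image at $\infty$ and put $j=\dim(U\cap\Fil)$. By (F1) the subsheaf
$\cU'=\iota^{-1}(V_pG\otimes\cO)$ has colength $u-j$ in $\cU$, concentrated at
$\infty$. As $\cU'$ embeds in a trivial bundle, we have
\begin{equation}\label{degree}
j-\lceil\xi(u)\rceil=\deg\cU'\leq 0\, .
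\end{equation}
If $i>\lceil\xi(u)\rceil$, then the image of $Y$ misses the Schubert variety
(\ref{schubert}) of a flag through $U$, and we are done. So we may assume that
$i=\lceil\xi(u)\rceil$ and $\xi(u)\notin\ZZ$.

Let $IG$ be the variety of isotropic subspaces of dimension $u$, and let
$\Omega\subset LG\times IG$ be given by $\dim(L\cap U)\geq i$. Take a Schubert
variety (\ref{schubert}) over the generic point of $IG$ and form its closure. This
is a cycle on $\Omega$ whose class restricts to the Schubert class on every
$LG\times\{U\}$. We pull back its class with supports under $Y\times S\to LG\times IG$.
This gives a class
$$
z\in H^{2|\kappa|}_Z(Y\times S,\ZZ/\ell^m)\, ,
$$
where $Z$ is the inverse image of $\Omega$. On $Y\times\{s_0\}$ it induces
$\pm Q_{\kappa}$.

We now decompose $Z$. The line bundle $(\det\cU)(-(u-i)\infty)$ has degree $0$. We
fix a trivialization of it over $C$. Its image under $\wedge^u\iota$ is a section
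$\Phi$ of $\wedge^u\cE$ over $S$. At a geometric point of $Z$ we have $j=i$ by
(\ref{degree}), so this line bundle is $\det\cU'$. There $\Phi$ is a non-zero
section of $\wedge^uV_pG\otimes\cO$. Now cover $Z$ by a perfectoid space. Since
perfectoid spaces are reduced, $\Phi$ lies in $\wedge^uV_pG\otimes\cO$ over this
cover. So it is a continuous, nowhere vanishing section of the local system
$\wedge^uV_pG$. Its valuation with respect to the lattice $\wedge^uT_pG$ is thus a
locally constant function $Z\to\ZZ$. Its level sets $Z_n$ are open and closed in
$Z$, and almost all of them are empty because $Z$ is quasi-compact. Accordingly
$z$ is a finite sum of classes $z_n$ with supports in the $Z_n$.

Let $z_n(s)\in H^*(Y,\ZZ/\ell^m)$ be the class induced by $z_n$ at $s\in S(C)$.
By base change \cite[Proposition 17.6]{Scholze} the higher direct images of
$\ZZ/\ell^m$ under $Y\times S\to S$ are constant, so $z_n(s_0)=z_n(s_1)$. On the
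other hand $s_0$ and $s_1$ define the same point of $IG$, while $\Phi$ is
multiplied by $p^r$. This gives $z_{n+r}(s_1)=z_n(s_0)$. The sequence $z_n(s_0)$ is
therefore periodic in $n$, and almost all its terms vanish. Hence all of them
vanish, and so does their sum $\pm Q_{\kappa}$.
\end{proof}
\end{section}

\begin{section}{Pairings on a monomial group scheme}\label{pairings}
In this section and the next we assume $d>0$. The calculations have to be done
with group schemes, since Dieudonn\'e modules over perfect rings would give
degrees only up to a power of $p$.

For a Young diagram $R$ let $K_R$ be the finite group scheme over $k$ whose
Dieudonn\'e module is the quotient of $A$ by the monomials outside $R$. Thus
$K_{\Gamma}$ has module $A/\fc$. Its Cartier dual $K_{\Gamma}^{\vee}$ is the
subgroup of a group of Witt vectors killed by these monomials. Multiplication by
Teichm\"uller representatives therefore gives an action of a torus $T\cong\GG_m$
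on $K_{\Gamma}$.

Dieudonn\'e theory is an equivalence over perfect rings, by a theorem of Gabber
(see \cite{Lau}). Suppose that the module of a finite group scheme $K'$ is killed
by the monomials outside $R$. Then this module is the perfection of the group
scheme $\underline{\Hom}(K_R,K')$. The latter is thus connected, and its dimension
is the length of the module.

The largest quotient of $K_{\Gamma}$ killed by Verschiebung is
$\alpha_{p^{\nu_1}}$. So
$$
P=\Hom(K_{\Gamma},\GG_a)=\Lie K_{\Gamma}^{\vee}
$$
has a basis $\chi_0,\chi_1,\ldots$ of $T$-eigenvectors with $\chi_a^p=\chi_{a-1}$
and $\chi_0^p=0$. We measure $T$-weights in $\QQ$ so that $\chi_0$ has weight $1$.
Then $\chi_a$ has weight $p^{-a}$.

The group scheme $\underline{\Hom}(K_{\Gamma},K_{\Gamma}^{\vee})$ of pairings
$K_{\Gamma}\times K_{\Gamma}\to\GG_m$ has dimension $\delta$ and Lie algebra
$P\otimes P$. Let $\cB$ be its reduced subgroup. Let $\cQ\subset\cB$ be the image
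of $\cB$ under $\beta\mapsto\beta-\beta^{\rm tr}$, with $\beta^{\rm tr}$ the
transposed pairing. Both groups are smooth.

\begin{lemma}\label{Lie}
\begin{enumerate}
\item The $\chi_a\otimes\chi_b$ with $(a,b)\in\Gamma$ form a basis of $\Lie\cB$.
\item The $k$-points of $\cQ$ are the pairings that are alternating on $A/\fc$. The
$\chi_a\otimes\chi_b-\chi_b\otimes\chi_a$ with $(a,b)\in\Gamma$ and $a>b$ form a
basis of $\Lie\cQ$. In particular $\dim\cQ=\delta-d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R\subset\Gamma$ be the rectangle with outer corner $(a,b)$ and let $R'$ be its
transpose. The groups $K_R$ and $K_{R'}$ are quotients of $K_{\Gamma}$. The group
scheme of pairings on $K_{R'}\times K_R$ has dimension $(a+1)(b+1)$. Its Lie
algebra has as a basis the $\chi_i\otimes\chi_j$ with $i\leq a$ and $j\leq b$. So it
is smooth, and hence is a subgroup of $\cB$. This exhibits $\delta=\dim\cB$
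independent elements of $\Lie\cB$ and proves (1).

A point of $\cB(k)$ is a $W$-bilinear pairing $\beta$ on $A/\fc$ with values in
$W[1/p]/W$ for which $F$ and $V$ are adjoint. It is given by an arbitrary value
$\beta(1,1)$ killed by $p^{f_0}$ and, for $c\geq 1$, by arbitrary values
$\beta(1,F^c)$ and $\beta(F^c,1)$ killed by $p^{f_c}$. Hence $\cQ(k)$ consists of
the alternating pairings, and $\dim\cQ=\sum_{c\geq 1}f_c=\delta-d$. By (1) the
$\delta-d$ tensors in (2) lie in $\Lie\cQ$, and they are independent.
\end{proof}
\end{section}

\begin{section}{A complete intersection over the leaf}\label{ci}
Fix a component $I$ and let $\Lambda$ be as in Corollary \ref{hull}. Let $H$ be the
polarized $p$-divisible group with module $\Lambda^t$. The kernel $\cK$ of
$H\to H^t$ has module $\Lambda/\Lambda^t$ and carries the perfect Weil pairing $e$.
Let $\cS$ be the projective scheme of subgroup schemes of $\cK$ of order
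$p^{\delta}$, and let $\cS^{\rm iso}\subset\cS$ be the closed subscheme of those on
which $e$ is trivial. Sending $K$ to $G=H/K$ embeds $\cS^{\rm iso}$ in $\cM$. By
(R1) and Corollary \ref{hull} the variety $I$ is the only component of
$\cS^{\rm iso}_{\rm red}$ of dimension $d$, and the others have smaller dimension.

We put
$$
\cV=\underline{\Hom}(K_{\Gamma},\cK)_{\rm red}\, .
$$
By Lemma \ref{conductor} this is a smooth connected group of dimension $2\delta$
with $\cV(k)=\Lambda/\Lambda^t$. The torus $T$ contracts it to the origin, so $\cV$
is equivariantly isomorphic to an affine space with positive weights. We write
$t$ for the equivariant class of a linear form of weight $1$. The equivariant
Chow group of $I\times\cV$ is then ${\rm CH}(I)[t]$.

We shall compare the two closed subschemes
$$
\begin{aligned}
\cT&=\{(K,\phi)\in I\times\cV : \phi \text{ factors through } K\}\, ,\\
\cN&=\{\phi\in\cV : \phi^*e \text{ is trivial}\}\, .
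\end{aligned}
$$
The projection to $\cV$ maps $\cT$ to $\cN$.

Choose a composition series of $\cK/K$ at the geometric generic point of $I$ and
take its closure in the scheme of flags of subgroups. This gives a projective
variety $I'$, a generically finite surjection $\pi:I'\to I$, and a chain of
locally free subgroups
$$
\cK=K_0\supset K_1\supset\cdots\supset K_{\delta}=K
$$
over $I'$. Each $K_{j-1}/K_j$ is the kernel of Frobenius on a line bundle
$\mathcal L_j$. We put $\alpha_j=c_1(\mathcal L_j)$.

\begin{lemma}\label{classT}
The scheme $\cT$ is irreducible of dimension $\delta+d$. Its equivariant class in
$I\times\cV$ is
$$
[\cT]=\Big(\prod_{(a,b)\in\Gamma}p^{-a}\Big)\,\frac{1}{\deg\pi}\;
\pi_*\prod_{j=1}^{\delta}(t+\alpha_j)\, .
$$
\end{lemma}
\begin{proof}
Let $\cT_j\subset I'\times\cV$ be the reduced locus where $\phi$ factors through
$K_j$. Its fibres over $I'$ are irreducible of dimension $2\delta-j$. Over
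$\cT_{j-1}$ the induced map $K_{\Gamma}\to K_{j-1}/K_j$ is $\chi_0$ times a section
of $\mathcal L_j$. This section has weight $1$ and its zero set is $\cT_j$. By the
fibre dimension every component of this divisor dominates $I'$. By induction
$\cT_j$ is irreducible and its class is a multiple of $\prod_{i\leq j}(t+\alpha_i)$.
As $\cT_{\delta}$ maps onto $\cT$, this proves the lemma up to the constant.

The constant is given by the class in $\cV$ of a general fibre of $\cT\to I$. For
general $K$ there is an isomorphism $\phi_0:K_{\Gamma}\to K$, by Lemma
\ref{conductor}. Since $K=K^{\perp}$, the fibre over $K$ is the kernel of the
surjective homomorphism $\cV\to\cB$ that sends $\phi$ to $e(\phi,\phi_0)$. This is
equivariant if $T$ acts on $\cB$ through the first argument. The class of the
kernel is $t^{\delta}$ times the product of the weights of $\Lie\cB$, and Lemma
\ref{Lie} gives these weights.
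\end{proof}

\begin{lemma}\label{classN}
The scheme $\cN$ is irreducible of dimension $\delta+d$ and $\cT$ maps onto it.
Its equivariant class in $\cV$ is
$$
[\cN]=t^{\delta-d}\prod_{(a,b)\in\Gamma,\ a>b}(p^{-a}+p^{-b})\, .
$$
\end{lemma}
\begin{proof}
The form on $D$ is alternating and $\cV$ is reduced. So by Lemma \ref{Lie} the rule
$\phi\mapsto\phi^*e$ defines a morphism $\cV\to\cQ$, and $\cN$ is its fibre over $0$.
Hence every component of $\cN$ has dimension at least $\delta+d$.

A $k$-point of $\cN$ is a vector $y\in\Lambda/\Lambda^t$ such that the form is
integral on $\Lambda^t+Ay$. Enlarge this lattice to a maximal integral Dieudonn\'e
lattice $M$. Then $M=M^t$. Indeed, otherwise $M^t/M$ has a submodule of length one,
and such a submodule is isotropic. So every point of $\cN$ factors through some
$K\in\cS^{\rm iso}(k)$. For each $K$ these points form a set of dimension $\delta$.
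The components of $\cS^{\rm iso}$ other than $I$ thus contribute a set of dimension
less than $\delta+d$, and $\cN$ is the image of $\cT$.

It follows that $\cN$ has codimension $\dim\cQ$. Its class is therefore the pull
back of the class of the origin of $\cQ$, where $T$ acts through both arguments.
The weights are given by Lemma \ref{Lie}.
\end{proof}

\begin{lemma}\label{birational}
The morphism $\cT\to\cN$ is an isomorphism of schemes over a dense open subset of
$\cN$.
\end{lemma}
\begin{proof}
Let $\cV^0\subset\cV$ be the open set where $\phi$ is a closed immersion and the
module of $\phi(K_{\Gamma})^{\perp}$ is cyclic. It meets $\cN$, by Lemma
\ref{conductor}. Taking the image of $\phi$ gives a morphism $\cV^0\to\cS$, and
$\cN^0=\cN\cap\cV^0$ is the inverse image of $\cS^{\rm iso}$. The part of $\cT$ over
$\cV^0$ maps isomorphically to the inverse image of $I$. So we must show that
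$\cN^0\to\cS$ factors through the reduced subscheme $I$.

We first show that the equivalence relation $\cV^0\times_{\cS}\cV^0$ is flat over
$\cV^0$. At a point of $\cV^0$ the module of $\phi(K_{\Gamma})^{\perp}$ is cyclic of
length $\delta$ and is killed by $\fc$, so it is isomorphic to $A/\fc$. A generator
extends to a neighbourhood in the perfection. Hence Zariski locally, and after
pulling back by a power of Frobenius (which is flat), there is an isomorphism
$\psi:K_{\Gamma}\to\phi(K_{\Gamma})^{\perp}$. Then $\phi'\in\cV^0$ has the same image
as $\phi$ if and only if the point $e(\phi',\psi)$ of $\cB$ is zero. These are
$\delta$ equations, and they cut out codimension $\delta$ in every fibre of a smooth
morphism. This proves flatness.

By Artin's theorem \cite[Tag 04S6]{Stacks} the quotient of $\cV^0$ by this relation
is an algebraic space $Y$. The map $\cV^0\to Y$ is faithfully flat of relative
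dimension $\delta$, and $Y\to\cS$ is a monomorphism. Let $Y^{\rm iso}$ be the inverse
image of $\cS^{\rm iso}$ in $Y$. By Lemma \ref{classN} it is irreducible of
dimension $d$ and its points map to $I$. The morphism $\cN^0\to\cS$ factors through
it. It now suffices to show that $Y^{\rm iso}$ is smooth, that is, that its tangent
spaces have dimension at most $d$.

Take a $k$-point $K=\phi_0(K_{\Gamma})$ of $Y^{\rm iso}$ and a tangent vector, given
by a subgroup $K_{\epsilon}\subset\cK$ over $k[\epsilon]$. The homomorphism
$K_{\epsilon}\to\cK/K=K^{\vee}$ is trivial modulo $\epsilon$. So it is given by a
tensor
$$
\theta\in\Hom(K,\GG_a)\otimes\Lie K^{\vee}=P\otimes P\, ,
$$
and $\theta$ determines the tangent vector. We make two observations about $\theta$.

First, $\theta\in\Lie\cB$. Indeed, over some faithfully flat $k[\epsilon]$-algebra
$B$ of finite type the group $K_{\epsilon}$ is the image of a point
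$\phi\in\cV^0(B)$. The point $e(\phi,\phi_0)\in\cB(B)$ is trivial modulo $\epsilon$,
so it is an element of $\Lie\cB\otimes B/\epsilon B$. This element is obtained from
$\theta$ by applying the automorphism $\phi_0^{-1}\phi$ modulo $\epsilon$ to the first
factor. We specialize to a $k$-point of $B$ and use that the automorphisms of
$K_{\Gamma}$ over $k$ preserve $\cB$.

Second, $\theta$ is symmetric. Put $G=H/K$ and $G_{\epsilon}=H/K_{\epsilon}$. The
Kodaira--Spencer class of $G_{\epsilon}$ in $\Lie G^t\otimes\Lie G$ is the class of
the Weil restriction of $G_{\epsilon}$ to $k$, viewed as an extension of $G$ by the
vector group $\Lie G$. The isogeny $H\to G_{\epsilon}$ shows that this extension is
the push-out of $0\to K\to H\to G\to 0$ along $\pm\theta$. So the class is the image
of $\pm\theta$ under the inclusions $K^{\vee}\subset G^t$ and $\cK/K\subset G$. The
principal polarization of $G$ identifies these two subgroups. It extends to
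$G_{\epsilon}$, and therefore the class is a symmetric tensor.

By Lemma \ref{Lie} the symmetric tensors in $\Lie\cB$ form a space of dimension
$\#\{(a,b)\in\Gamma : a\geq b\}=d$, also for $p=2$. This finishes the proof.
\end{proof}
\end{section}

\begin{section}{Determination of the Chern numbers}\label{numbers}
We keep the notation of the preceding section and write
$$
E(z)=\prod_{j=1}^{\delta}(1+\alpha_jz)=\sum_iE_iz^i\, .
$$

\begin{proposition}\label{bezout}
We have $\int_{I'}E_d=b_{\nu}(p)\deg\pi$, with $b_{\nu}(p)$ as in (\ref{kawanaka}).
\end{proposition}
\begin{proof}
By Lemma \ref{birational} the push forward of $[\cT]$ to $\cV$ is $[\cN]$. Only the
term $E_dt^{\delta-d}$ in Lemma \ref{classT} contributes to it. With Lemma
\ref{classN} and the symmetry of $\Gamma$ we get
$$
\frac{1}{\deg\pi}\int_{I'}E_d=\prod_{a>b}(p^{-a}+p^{-b})\prod_{(a,b)}p^a
=\prod_{a>b}(p^a+p^b)\prod_{a=b}p^a\, ,
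$$
where all products run over boxes of $\Gamma$. The boxes with $a\geq b$ are the
$(i-1+c,\,i-1)$ with $0\leq c<\nu_i$, so the right hand side is $b_{\nu}(p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{NumberThm}]
For $d=0$ there is nothing to prove. A partition $\kappa\neq\nu$ of $d$ has
$\kappa_i>\nu_i$ for some $i$, so $\int_IQ_{\kappa}=0$ by Theorem \ref{VanThm}.

To find the remaining number we express the Hodge bundle through the chain of
isogenies, as Ekedahl did for flag type quotients (see \cite{vdG-H}). The isogeny
$H/K_j\to H/K_{j-1}$ induces a map of Lie algebras with kernel $\mathcal L_j$ and
cokernel $\mathcal L_j^{\otimes p}$, and the group $H/K_0=H^t$ is constant. So the
Chern polynomial of $\Lie G=\EE^{\vee}$ on $I'$ is $E(z)/E(pz)$. By (\ref{mumford})
this gives $\lambda(z)=E(pz)/E(z)$. We solve for $E$ and use (\ref{cauchy}):
$$
E(z)=\prod_{j\geq 1}\lambda(p^{-j}z)\, ,\qquad
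E_d=\sum_{|\kappa|=d}P_{\kappa}(p^{-1},p^{-2},\ldots)\,Q_{\kappa}\, .
$$
When we integrate, only the term $\kappa=\nu$ survives. By (\ref{kawanaka}) and
Proposition \ref{bezout} we find
$$
b_{\nu}(p)=\frac{b_{\nu}(p)}{h_{\nu}(p)}\int_IQ_{\nu}\, ,
$$
and this proves the theorem.
\end{proof}

\begin{corollary}
If $\nu$ has $l$ parts, then the degree of $I$ with respect to $\det\EE$ is
$$
\int_I\lambda_1^d=2^{d-l}\,d!\,\prod_h\frac{p^h-1}{h}\, ,
$$
where $h$ runs over the hook lengths of the shifted diagram of $\nu$.
\end{corollary}
\begin{proof}
The coefficient of $Q_{\nu}$ in $\lambda_1^d$ is $2^{d-l}$ times the number
$d!/\prod h$ of standard shifted tableaux of shape $\nu$, see \cite[III.8]{Macdonald}.
\end{proof}
\end{section}

\begin{section}{The cycle class of an isogeny leaf}\label{chow}
It remains to show that the class of a non-supersingular leaf is tautological. We
add a symplectic level $n\geq 3$ structure prime to $p$ and push all cycles down to
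$\A_g$ at the end.

Fix a supersingular principally polarized $p$-divisible group $G_0$. Let $\cM_0$ be
its reduced Rapoport--Zink space and let $J_0$ be its group of isometric
quasi-isogenies. Let $\Sigma$ be the profinite set of $k$-points $X$ of the moduli
space together with a polarized isomorphism $X[p^{\infty}]\cong G_0$. This is an
adelic quotient of a definite quaternion unitary group, so it has a
$J_0$-invariant probability measure that is rational on open and closed sets. Each
$x\in\Sigma$ gives a uniformization $\Theta_x$. By \cite[Chapter 6]{R-Z} these
identify the supersingular locus with $(\Sigma\times\cM_0)/J_0$. We call a cycle $z$
on the supersingular locus {\sl homogeneous} if $\Theta_x^*z$ does not depend on $x$.

The proof of the next lemma follows the method of Brokemper \cite{Brokemper} and
of Wedhorn and Ziegler \cite{W-Z}.

\begin{lemma}\label{homogeneous}
The class in $\tilde{\A}_g$ of a homogeneous cycle is tautological.
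\end{lemma}
\begin{proof}
Let $\mathcal D_m$ be the stack of $m$-truncated symplectic displays of rank $2g$.
It is the quotient of the smooth variety ${\rm Sp}_{2g}(W_m)$ by a smooth group
$\mathcal H_m$, and $\mathcal H_m\to\mathcal H_1$ is surjective with unipotent
kernel. The display of the universal $p$-divisible group \cite{Lau} gives a
morphism from the moduli space to $\mathcal D_m$. This morphism is smooth along the
$p$-rank zero locus $V_0$. Indeed, a deformation of the truncated display lifts to
a deformation of the display. That gives a deformation of the polarized formal
group by \cite{Zink,Lau}, and one of the abelian variety by Serre--Tate.

For large $m$ the truncated display at a geometric point determines the polarized
$p$-divisible group \cite{Vasiu}. In a homogeneous cycle of pure dimension, the
union of the components with a given coefficient is then a union of fibres. So the
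cycle is the pull back of a cycle on the reduced $p$-rank zero substack of
$\mathcal D_m$.

The stack $\mathcal D_1$ has finitely many points, which correspond to the
Ekedahl--Oort strata. Their reduced stabilizers are extensions of finite groups by
connected unipotent groups \cite[Theorem 8.1]{PWZ}. The inverse image of such a
point in $\mathcal D_m$ is therefore the quotient of an affine space by a group
scheme whose reduced subgroup is of the same kind. Its rational Chow group is
spanned by the fundamental class. By excision our cycle is rationally equivalent
on $V_0$ to a combination of closed Ekedahl--Oort strata. Since $V_0$ is complete,
the equivalence holds on $\tilde{\A}_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ClassThm}]
Choose a point $G$ of the component $I$ with $a$-number at most $1$. Let
$\mathcal C\subset\A_g$ be its central leaf, the locus of all $X$ whose polarized
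$p$-divisible group is geometrically isomorphic to $G$. Each $X\in\mathcal C(k)$
gives a cycle $z_X=\Theta_*[I]$. It does not depend on the chosen isomorphism,
because $I$ is the only component through $G$. The given leaf is one of these
cycles.

There is a finite cover $\mathcal C'\to\mathcal C$ and a morphism
$\mathcal C'\times I\to\A_g$ whose fibres over $\mathcal C'$ are these
uniformizations \cite[Theorems 1.3 and 5.3]{Oort-Fol}. Since $\xi$ is not
supersingular, $\mathcal C$ is irreducible by a theorem of Chai and Oort
\cite[Theorem 4.1]{C-O}. So we may take $\mathcal C'$ irreducible, and all the $z_X$
are algebraically equivalent.

The closure of $\mathcal C$ contains a supersingular point. For $p$-rank zero this
follows from \cite[Proposition 6]{Chai}, as the closure is complete and stable under
the Hecke correspondences prime to $p$. The general case follows by taking products
with elliptic curves. So there is a principally polarized $p$-divisible group
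$\mathcal G$ over $R=k[[t]]$ whose geometric generic fibre is isomorphic to $G$ and
whose special fibre $G_0$ is supersingular. We use this $G_0$ to define $\cM_0$ and
$\Sigma$.

The principally polarized groups quasi-isogenous to $\mathcal G$, with a fixed bound
on the denominators, form a projective $R$-scheme. For a suitable bound, and after
a finite extension of $R$, the component $I$ defines a cycle on its generic fibre.
Let $z_0$ be the specialization of this cycle. It is a cycle on $\cM_0$ with
complete support.

For each $x\in\Sigma$ the Serre--Tate theorem gives a principally polarized abelian
scheme over $R$ with special fibre $x$ and $p$-divisible group $\mathcal G$. Its
generic fibre lies in $\mathcal C$. Hence $\Theta_{x*}z_0$ is a specialization of a
member of the family over $\mathcal C'$, and it is algebraically equivalent to $z_X$.
The same then holds for the average
$$
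z=\int_{\Sigma}\Theta_{x*}z_0\;dx\, ,
$$
which is a finite rational combination of such cycles. The pull back of $z$ under any
$\Theta_x$ is the locally finite cycle $\int_{J_0}j_*z_0\,dj$, for a Haar measure
that does not depend on $x$. So $z$ is homogeneous, and its class is tautological by
Lemma \ref{homogeneous}.

The Jacobian of a curve has only torsion points over $\overline{\FF}_p$. So
algebraic and rational equivalence agree with rational coefficients, and $[I]$ lies
in $R_g$. By (\ref{duality}) a class in $R_g$ is determined by its products with the
$Q_{\kappa}$. These are given by Theorem \ref{NumberThm}, and the formula follows.
\end{proof}
\end{section}

\begin{section}{The supersingular locus}
For the supersingular polygon we have $\nu=(g-1,g-3,\ldots)$ and
$\nu^{\vee}=(g,g-2,\ldots)$. We count each irreducible component of $S_g$ with the
inverse of the order of its automorphism group as weight. By \cite{L-O} and the mass
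formulas of \cite{Ekedahl,H-I} (see also \cite[Section 3]{vdG-H}) the total weight is
$m_g(p)\,v(g)$, where
$$
m_g(p)=\begin{cases}\prod_{i=1}^g(p^i+(-1)^i) & \text{for $g$ odd},\\
\prod_{i=1}^{g/2}(p^{4i-2}-1) & \text{for $g$ even}.\end{cases}
$$

\begin{corollary}\label{Sg}
In the rational Chow ring of $\tilde{\A}_g$ we have
$$
[S_g]=m_g(p)\;h_{(g-1,g-3,\ldots)}(p)\;Q_{(g,g-2,\ldots)}\, .
$$
\end{corollary}
\begin{proof}
The fundamental cycle of the supersingular locus is homogeneous, so its class is
tautological. With level structure, the uniformization maps a component $I$ of
$\cM_0$ birationally onto a component of the supersingular locus. Hence
$\deg Q_{\kappa}[S_g]=m_g(p)\,v(g)\int_IQ_{\kappa}$. Now apply Theorem
\ref{NumberThm} and (\ref{duality}).
\end{proof}

\begin{remark}\label{comparison}
For $g=1,2,3$ we recover the classes $(p-1)\lambda_1$, $(p-1)(p^2-1)\lambda_2$ and
$(p-1)^2(p^3-1)(p^4-1)\lambda_3\lambda_1$ of \cite{vdG}. For $g=4$ we find
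$$
[S_4]=(p-1)^2(p^2-1)(p^3-1)(p^4-1)(p^6-1)\,\lambda_4\lambda_2\, ,
$$
which is $p+1$ times the class stated in \cite[Theorem 1.2]{vdG-H}. In our calculation
$\cN$ is cut out in this case by the two conditions $\langle y,F^2y\rangle\in W$ and
$\langle y,Fy\rangle\in W$, and the factor $p+1$ comes from the degree of the second.
For $g=5$ the class is a multiple of
$Q_{(5,3,1)}=\lambda_5\lambda_3\lambda_1-2\lambda_5\lambda_4$, and not of the monomial
$\lambda_5\lambda_3\lambda_1$ of \cite[Theorem 1.1]{vdG-H}. That monomial has non-zero
product with $Q_{(3,2,1)}$, which vanishes on every component of $S_5$ by Theorem
\ref{VanThm}.
\end{remark}
\end{section}

\begin{section}{Jacobians on the leaves for $g=5$ and $g=6$}
By Theorem \ref{ClassThm} one tautological intersection number can force a
subvariety to meet every leaf in a Newton stratum. We apply this to the Torelli
locus. The polygons with $\xi(g)=(g-1)/2$ are those that have, for some $m\geq 0$, one
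simple summand of slope $m/(2m+1)$, one of slope $(m+1)/(2m+1)$, and otherwise only
the slope $1/2$. For all of them $\nu=(g-2,g-4,\ldots)$.

\begin{corollary}\label{Jac}
Let $g=5$ or $g=6$ and let $p$ be any prime. Every abelian variety of dimension $g$
over $\overline{\FF}_p$ with $\xi(g)=(g-1)/2$ is isogenous to the Jacobian of a curve
of compact type. If the abelian variety is simple, the curve is smooth.
\end{corollary}
\begin{proof}
The abelian variety is isogenous to a principally polarized one, which lies on an
isogeny leaf $I$. The degrees of tautological classes on the closure $T_g$ of the
Torelli locus are Hodge integrals and do not depend on the characteristic. By Faber
\cite{Faber} they agree, up to a positive factor, with the degrees of their products
with
$$
\begin{aligned}
&72\lambda_1\lambda_2-48\lambda_3 && (g=5),\\
&384\lambda_1\lambda_2\lambda_3-1152\lambda_2\lambda_4
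+\tfrac{474048}{691}\lambda_1\lambda_5-\tfrac{248064}{691}\lambda_6 && (g=6).
\end{aligned}
$$
The coefficients of $Q_{(3,1)}$ in $\lambda_1^2\lambda_2$ and $\lambda_1\lambda_3$ are
$4$ and $1$. The coefficients of $Q_{(4,2)}$ in the four monomials for $g=6$ are $6$,
$1$, $0$ and $0$. Since $[I]$ is tautological, we find, up to the same factor,
$$
\deg\lambda_1[T_5][I]=240\,h_{(3,1)}(p)\, ,\qquad
\deg\,[T_6][I]=1152\,h_{(4,2)}(p)\, .
$$
These numbers are not zero, so $T_g$ meets $I$. As $I$ lies in $\A_g$, a point of
intersection is the Jacobian of a curve of compact type.
\end{proof}
\end{section}

\end{document}
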